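\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}

\title{\bf Logarithmic corrections and the $\eps$-expansion\\ for near-critical long-range percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study long-range percolation on $\Z^d$, $d\le5$, with kernel $\|x-y\|^{-d-\alpha}$, on both sides of its critical point. At the upper-critical dimension $d=3\alpha$ we prove that the susceptibility and the density of the infinite cluster each exceed their mean-field values by a factor of order exactly $(\log 1/|\beta-\beta_c|)^{1/4}$. Below the upper-critical dimension, when $\eps=3-d/\alpha$ is small and positive, we prove the first-order Wilson--Fisher expansion of the critical exponents: the susceptibility exponent is $1+\eps/4+o(\eps)$, the density exponent is $1-\eps/4+o(\eps)$, the gap exponent is $2+o(\eps)$, and $\delta=(d+\alpha)/(d-\alpha)$ exactly.

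Both results come from a differential inequality showing that the classical fluctuation bound on the derivative of the susceptibility is sharp to first order in the renormalised coupling constant.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Logarithmic corrections at the upper-critical dimension}

\emph{Long-range percolation} on $\Z^d$ is the random graph in which distinct vertices $x$ and $y$ are joined, independently of all other pairs, with probability $1-\exp(-\beta\|x-y\|^{-d-\alpha})$. Here $\|\cdot\|$ is a fixed norm and $0<\alpha<d$. We write $K$ for the cluster of the origin and $\beta_c=\beta_c(\alpha)$ for the critical point. When the triangle diagram is finite at $\beta_c$, theorems of Aizenman and Newman \cite{AN} and Barsky and Aizenman \cite{BA} give the mean-field estimates
\[
\E_{\beta_c-h}|K|\asymp h^{-1},\qquad \P_{\beta_c}(|K|\ge n)\asymp n^{-1/2},\qquad \P_{\beta_c+h}(|K|=\infty)\asymp h .
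\]
The symbols $\asymp$, $\preceq$ and $\succeq$ indicate that positive constant factors are ignored. For $\alpha<2$ the triangle condition holds when $d>3\alpha$ \cite{HHS,LRP1}, and the diagram diverges logarithmically at the \textbf{upper-critical dimension} $d=3\alpha$.

Hutchcroft \cite{Tri} found a differential inequality for the susceptibility that tolerates such a divergence. For the hierarchical version of the model with $d=3\alpha$, he deduced that the three estimates above fail by at most the square of a logarithm, a bound he did not expect to be sharp. Adapting a method of Dewan and Muirhead \cite{DM}, he also proved \cite[Remark 1.4]{Tri} that
\begin{equation}\label{eq:DM}
\P_{\beta_2}(|K|\ge n)\le 2\P_{\beta_1}(|K|\ge n)+\frac{C(\beta_2-\beta_1)^2}{\beta_1}\sum_{j=1}^n\P_{\beta_1}(|K|\ge j)
\end{equation}
for $\beta_2\ge\beta_1>0$, where $C=4\sum_{x\neq0}\|x\|^{-d-\alpha}$ in our setting. Later he determined the behaviour \emph{at} $\beta_c$, first on the hierarchical lattice \cite{Hier} and then on $\Z^d$ \cite{LRP3}: if $d=3\alpha<6$ then $\P_{\beta_c}(|K|\ge n)\asymp n^{-1/2}(\log n)^{1/4}$. Through \eqref{eq:DM}, this bounds the susceptibility from below and the density from above. Our first theorem supplies the matching bounds.

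\begin{theorem}\label{thm:log}
Let $1\le d\le 5$ and $\alpha=d/3$. Then, as $h\downarrow0$,
\[
\E_{\beta_c-h}|K|\asymp \frac1h\Bigl(\log\frac1h\Bigr)^{1/4},\qquad
\frac{\E_{\beta_c-h}|K|^2}{\E_{\beta_c-h}|K|}\asymp\frac1{h^2},\qquad
\P_{\beta_c+h}(|K|=\infty)\asymp h\Bigl(\log\frac1h\Bigr)^{1/4}.
\]
\end{theorem}

Thus the inequalities $\theta_\beta\le\theta_\delta\le\theta_\gamma$ between logarithmic exponents found in \cite{Tri} are all equalities for this model. Essam, Gaunt and Guttmann \cite{EGG} predicted the same coincidence, with common value $2/7$, for nearest-neighbour percolation on $\Z^6$. We do not treat that model.

\subsection{The $\eps$-expansion below the upper-critical dimension}

Below the upper-critical dimension, near-critical exponents are not expected to have closed forms in general. Following Wilson and Fisher \cite{WF}, physicists expand them in the dimension deficit, which here is
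\[
\eps=3-d/\alpha .
\]
For long-range percolation this is done non-rigorously, through a formal limit of Potts field theories; see \cite{PL} and the recent paper \cite{LCFD}. Slade \cite{Slade} proved such an expansion for long-range $O(n)$ models, using a spin representation that percolation lacks. Our second theorem is, to our knowledge, the first rigorous $\eps$-expansion of near-critical exponents for percolation on $\Z^d$. Throughout, $\kappa=1/42$.

\begin{theorem}\label{thm:eps}
Let $1\le d\le5$. There exist $\eps_0>0$ and $C<\infty$ such that the following holds whenever $0<\eps<\eps_0$. Set
\[
\gamma_0=\frac{4\alpha}{d+\alpha},\qquad b_0=\frac{2(d-\alpha)}{d+\alpha},\qquad \vartheta=C\eps^{1+\kappa}.
\]
Then $\P_{\beta_c}(|K|\ge n)\asymp n^{-(d-\alpha)/(d+\alpha)}$ as $n\uparrow\infty$, and as $h\downarrow0$,
\begin{align*}
h^{-\gamma_0}&\preceq\E_{\beta_c-h}|K|\preceq h^{-\gamma_0-\vartheta},\\
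h^{-2}&\preceq\E_{\beta_c-h}|K|^2\big/\E_{\beta_c-h}|K|\preceq h^{-2-\vartheta},\\
h^{b_0+\vartheta}&\preceq\P_{\beta_c+h}(|K|=\infty)\preceq h^{b_0}.
\end{align*}
The implicit constants may depend on $\alpha$.
\end{theorem}

Since $\gamma_0=1+\eps/4+O(\eps^2)$ and $b_0=1-\eps/4+O(\eps^2)$, this gives the expansions stated in the abstract. We do not prove that the three near-critical exponents exist as limits; the expansions hold for their upper and lower versions alike. The critical volume tail was obtained in \cite{LRP2} for $d/3<\alpha<1$, and for larger $\alpha$ under a hypothesis on the correlation length. For $d=3,4,5$ we have $\alpha>1$, and Theorem \ref{thm:eps} needs no such hypothesis.

\subsection{About the proof}

We use the real-space renormalisation scheme of \cite{Hier,LRP1}, in which edges are added in order of length. Write $\chi=\E|K|$ and $\chi_2=\E|K|^2$. Interactions between clusters slowly reduce the two \emph{vertex factors}
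\[
u=\chi_2/\chi^3\qquad\text{and}\qquad v=\chi^{-2}\,\partial_\beta\chi .
\]
The first governs the critical volume tail, and was analysed for $\eps=0$ in \cite{LRP3}. The second governs the width of the critical window. The fluctuation method of Aizenman, Kesten and Newman \cite{AKN,Newman} gives $v\preceq\sqrt u$. Our main estimate, Theorem \ref{thm:main}, reverses this inequality up to a loss of order $g^{1+\kappa}$ per scale, where $g$ is the renormalised coupling constant. Since $g$ is of order $1/\log r$ at length $r$ when $\eps=0$, and of order $\eps$ when $\eps>0$, both theorems follow.

The difficulty is that the usual diagrammatic bounds omit the vertex factors, and are wasteful by a power of $r$ when $\eps>0$. We avoid them by conditioning on a skeleton of the cluster. The rest of the cluster is then the cluster of a Poisson set of points, and the probability that such a set blocks an independent connection can be computed exactly. The only substantial external input is Theorem \ref{thm:input}, which we use to find one scale at which the coupling is small.

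\section{The cut-off model}

Let $\beta_0=\beta_c(d/3)$. We always take $d/3\le\alpha\le d/3+1/20$ and $\beta_0/2\le\beta\le2\beta_0$, so that $\alpha\le2d/5$ and $2/\alpha-1\ge1/10$. Until Section \ref{sec:final}, all constants depend only on $d$ and the norm. We use the Harris and BK inequalities freely; see \cite{Grimmett}.

For $r\ge1$, the \textbf{cut-off model} has a Poisson number of edges between $x$ and $y$, with mean $\beta(\|x-y\|^{-d-\alpha}-r^{-d-\alpha})_+$. Let $B=\{x\in\Z^d:\|x\|\le r\}$, let $k=\one_B/|B|$, and put
\[
W=\beta\sum_{x\in\Z^d}(\|x\|\vee r)^{-d-\alpha}\asymp r^{-\alpha},\qquad t=-\log(W/\beta).
\]
We regard $t$ as time, and a prime denotes $d/dt$. Edges between $x$ and $y$ arrive at rate $Wk(x-y)$, we have $W'=-W$, and the original model is reached at $t=\infty$. It is convenient to allow loops, which affect nothing. Unadorned symbols $\P$ and $\E$ refer to the cut-off model at time $t$.

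Let $K_z$ be the cluster of $z$, and let $K_z^S$ be its cluster after the vertex set $S$ is deleted, so that $K_z^S=\varnothing$ if $z\in S$. Set $\tau(x)=\P(0\leftrightarrow x)$ and
\begin{gather*}
\chi_p=\E|K|^p,\qquad \chi=\chi_1,\qquad m=\frac{\chi_2}{\chi},\qquad u=\frac{\chi_2}{\chi^3},\qquad \mu_p=\frac{\chi_p}{\chi m^{p-1}}\ge1,\\
\phi=W\chi,\qquad g=u^2W^{-\eps},\qquad \hat g=\frac{m^2}{\chi|B|}\asymp g\phi^3 .
\end{gather*}
We measure the effect of deleting $S$ by
\[
\Psi(S)=\sum_z\bigl(\chi-\E|K_z^S|\bigr),\qquad D_x(S)=\sum_zk(z-x)\bigl(\chi-\E|K_z^S|\bigr)\le\frac{\Psi(S)}{|B|},
\]
and we put $a_p=\E[|K|^pD_0(K)]/(\chi\chi_p)$. The following standard inequality is also basic to \cite{Hier,LRP1}.

\begin{lemma}\label{lem:cut}
For Bernoulli percolation on any graph whose cluster sizes have finite moments, and for $i,j\ge1$,
\[
\E\Bigl[|K_o|^i\Bigl(\E|K_z|^j-\E|K_z^S|^j\big|_{S=K_o}\Bigr)\Bigr]
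=\E|K_o|^i\,\E|K_z|^j-\E\bigl[|K_o|^i|K_z|^j;o\nlr z\bigr]
\le\E\bigl[|K_o|^{i+j};z\in K_o\bigr].
\]
\end{lemma}

\begin{proof}
For the equality, condition on $K_o$. For the inequality, note that Harris's inequality gives $\E|K_o|^i\,\E|K_z|^j\le\E|K_o|^i|K_z|^j$.
\end{proof}

While $\chi<\infty$, cluster sizes have exponential tails \cite{AN}, and all the quantities we consider are continuous in the parameters apart from the jumps of $B$. Russo's formula and translation invariance give
\begin{equation}\label{eq:flow}
\chi_p'=W\sum_{j=1}^p\binom pj\sum_zk(z)\,\E\bigl[|K_0|^{p+1-j}|K_z|^j;0\nlr z\bigr].
\end{equation}
By Lemma \ref{lem:cut}, the sum over $z$ lies between $(1-\mu_{p+2}\hat g)\chi_{p+1-j}\chi_j$ and $\chi_{p+1-j}\chi_j$. Likewise $0\le a_p\le\mu_{p+2}\hat g$. The cases $p=1,2$ of \eqref{eq:flow} give
\begin{equation}\label{eq:flows}
\begin{aligned}
(\log\chi)'&=\phi(1-a_1),&(\log\chi_2)'&=3\phi(1-a_2),\\
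(\log\phi)'&=\phi(1-a_1)-1,\qquad&(\log g)'&=\eps-6\phi(a_2-a_1).
\end{aligned}
\end{equation}

\begin{theorem}[Hutchcroft \cite{LRP1,LRP3}]\label{thm:input}
Let $d=3\alpha<6$ and $\beta=\beta_c$. As $t\to\infty$ we have $\phi\to1$, $u\to0$, and $\mu_p\to(2p-3)!!$ for each $p$.
\end{theorem}

This combines the hydrodynamic condition and second-moment estimate of \cite{LRP3} with the moment asymptotics derived from that condition in \cite{LRP1}. Of the last assertion we use only that each $\mu_p$ is bounded.

Let $\sigma=\sum_x|x|^2\tau(x)$, where $|\cdot|$ is the Euclidean norm, and let $\Gamma=\sigma\chi^{-2}e^{-(2/\alpha-1)t}$. Call the model \textbf{regular} at time $t$ if $\Gamma\le M$ and $\mu_p\le M_p$ for $3\le p\le6$.

\begin{lemma}\label{lem:regular}
The constants $M,M_3,\dots,M_6$ and $c_0>0$ can be chosen so that regularity, once it holds, persists for as long as $(1+\phi)\hat g\le c_0$, and so that it holds with strict inequalities for all large $t$ when $(\alpha,\beta)=(d/3,\beta_0)$. At regular times,
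\begin{equation}\label{eq:reg}
a_1,a_2\preceq\hat g,\qquad \sigma\preceq\phi\chi r^2,\qquad \P(|K|\ge m/2)\succeq\chi/m .
\end{equation}
\end{lemma}

\begin{proof}
The first two bounds in \eqref{eq:reg} are immediate. The third follows from
\[
\chi_2/2\le\E\bigl[|K|^2;|K|\ge m/2\bigr]\le\chi_3^{2/3}\,\P(|K|\ge m/2)^{1/3}.
\]
For $p\geq3$, \eqref{eq:flow} and \eqref{eq:flows} yield
\[
\mu_p'\le\phi\Bigl[\sum_{j=2}^{p-1}\binom pj\mu_{p+1-j}\mu_j-\bigl(p-2-3(p-1)a_2\bigr)\mu_p\Bigr].
\]
If $a_2\le1/30$, the right side is negative at $\mu_p=M_p$ once $M_p$ is large in terms of $M_3,\dots,M_{p-1}$. Next, $\tau'\le W\tau*k*\tau$ and symmetry give $\sigma'\le2\phi\sigma+CW\chi^2r^2$. Hence
\[
\Gamma'\le(2\phi a_1-1/10)\Gamma+C,
\]
which is negative for large $\Gamma$ if $\phi a_1\le1/40$. These two inequalities, together with Theorem \ref{thm:input}, prove the lemma.
\end{proof}

Let $g_*>0$ be a small constant. It will be required to be small in terms of other constants, none of which depends on it. By Theorem \ref{thm:input} and continuity, we can choose a time $t_*$ and a rectangle
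\[
U=[d/3,d/3+\eta]\times[\beta_0-\eta,\beta_0+\eta]
\]
such that for every $(\alpha,\beta)\in U$ the model is regular at time $t_*$, with
\[
|\phi(t_*)-1|<1/100,\qquad g(t_*)\le g_*/2,\qquad \eps\le g(t_*)^2 .
\]
From now on $(\alpha,\beta)\in U$. We define the \textbf{exit time}
\[
T=T(\beta)=\inf\{t\ge t_*:|\phi-1|=1/100\}.
\]

\section{Derivation of the main differential inequality}

Let $k_*$ be the kernel $k$ at time $t_*$, and define
\[
\psi=\sum_ak_*(a)\,\E\bigl[|K_0||K_a|;0\nlr a\bigr],\qquad \rho=\frac{\psi^2}{\chi\chi_2}.
\]
Up to a constant, $\psi$ is the part of $\partial_\beta\chi$ contributed by edges of length at most $r(t_*)$. The goal of this section is the following theorem. Put $t_1=t_*+\log(1/g(t_*))$.

\begin{theorem}\label{thm:main}
For $t\in[t_*,T]$ the model is regular, $g\le g_*$, and $(\log\rho)'\ge-C$. For $t\in[t_1,T]$,
\[
\eps-Cg\le(\log g)'\le\eps-cg\qquad\text{and}\qquad(\log\rho)'\ge-Cg^{1+\kappa}.
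\]
\end{theorem}

Define a probability measure on pairs of distinct clusters, each with a marked point, by
\[
\E^\circ f=\frac1\psi\sum_ak_*(a)\,\E\Bigl[\one(0\nlr a)\sum_{x\in K_0,\,y\in K_a}f(K_0,K_a,x,y)\Bigr],
\]
and set
\begin{gather*}
a_\circ=\frac1\chi\E^\circ D_x(K_0\cup K_a),\qquad a_\times=\frac1\chi\E^\circ\sum_{z\in K_0,\,z'\in K_a}k(z-z'),\\
N=\E^\circ\Bigl[\frac{\Psi(K_0\cup K_a)+|K_0\cup K_a|^2}{m^2}+\frac{|x-y|^2}{r^2}\Bigr].
\end{gather*}
Note that $a_\circ,a_\times\le\hat gN$. An arriving edge changes $\psi$ either by attaching a third cluster to one of the pair or by joining the pair. Therefore $(\log\psi)'=\phi(2-2a_\circ-a_\times)$, and by \eqref{eq:flows},
\begin{equation}\label{eq:rho}
(\log\rho)'=\phi\,(a_1+3a_2-4a_\circ-2a_\times).
\end{equation}

In the rest of this section we fix $t\in[t_*,T]$ and \emph{assume that $g\le g_*$ on $[t_*,t]$}. The model is then regular on this interval, and $|(\log g)'-\eps|\le Cg$. It follows that $g\succeq\eps$ throughout the interval, and hence that
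\begin{equation}\label{eq:slow}
|(1/g)'|\preceq1,\qquad|(\log u)'|\preceq g .
\end{equation}

\begin{prop}\label{prop:main}
We have $N\preceq1$. If $t\ge t_1$, there are numbers $A\geq0$ and $Q\asymp g$ such that, up to errors of order $g^{1+\kappa}$,
\[
a_1=A,\qquad a_2\ge A+2Q,\qquad a_\circ\le A+Q,\qquad a_\times\le Q .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main} given Proposition \ref{prop:main}]
Substitute the proposition into \eqref{eq:flows} and \eqref{eq:rho}. The terms involving $A$ and $Q$ cancel in \eqref{eq:rho}, while $a_2-a_1\succeq g$. This gives the differential inequalities for as long as $g\le g_*$. By \eqref{eq:slow}, $g$ cannot reach $g_*$ by time $t_1$. It cannot do so later because $\eps\le g_*^2<cg_*$.
\end{proof}

\subsection{Skeletons}

We compare time $t$ with an earlier time $t^-=t-\log\lambda\ge t_*$, where $1\le\lambda\le g^{-1/7}$. By \eqref{eq:slow}, $g$ varies by a bounded factor on $[t^-,t]$, and the choice $\lambda=g^{-1/7}$ is allowed when $t\ge t_1$. A superscript $-$ refers to time $t^-$. We call the clusters at time $t^-$ \textbf{small}, and the edges arriving in $(t^-,t]$ \textbf{new}. New edges have intensity $I=\int_{t^-}^tWk\,ds$, which satisfies
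\begin{equation}\label{eq:I}
\|I\|_1=(\lambda-1)W\preceq\frac\lambda\chi,\qquad\|I\|_\infty\preceq\frac{\lambda^4}{\chi|B|}.
\end{equation}
Put $b=\chi^-\|I\|_1$ and
\[
\chi^*=\chi_1^*=\frac{\chi^-}{1-b},\qquad\chi_2^*=\frac{\chi_2^-}{(1-b)^3},\qquad
\chi_3^*=\frac{\chi_3^-}{(1-b)^4}+\frac{3(\chi_2^-)^2\|I\|_1}{(1-b)^5},\qquad\psi^*=\frac{\psi^-}{(1-b)^2}.
\]

\begin{lemma}\label{lem:tree}
We have $1-b\asymp1/\lambda$, $u^-=(1+O(g\lambda))u$, $m^-\asymp m/\lambda^2$, and
\[
(1-Cg\lambda)\chi_p^*\le\chi_p\le\chi_p^*\qquad(p=1,2,3).
\]
\end{lemma}

\begin{proof}
Integrating $(1/\chi)'=-W(1-a_1)$ gives $(1-b)/\chi^-=(1-O(g\lambda))/\chi$. With \eqref{eq:slow}, this proves the first three claims. As functions of $\|I\|_1$, the $\chi_p^*$ solve the monotone system
\[
\frac{d\chi^*_p}{d\|I\|_1}=\sum_{j=1}^p\binom pj\chi^*_{p+1-j}\chi^*_j .
\]
By \eqref{eq:flow}, the $\chi_p$ solve it up to a factor in $[1-Cg,1]$. So $\chi_p$ lies between $\chi_p^*$ and the same expression with $\|I\|_1$ replaced by $(1-Cg)\|I\|_1$. The ratio of these is $1-O(g\lambda)$.
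\end{proof}

A \textbf{skeleton} for a list of points is a finite tree whose nodes are distinct small clusters and whose edges are new edges, such that every listed point lies in a node and every leaf contains a listed point. Connected points always have a skeleton. We write $S$ for the union of its nodes.

Let $\nu_p$ be the measure obtained by taking the expected sum over $x_1,\dots,x_p$ and over all skeletons for $(0,x_1,\dots,x_p)$. Its mass is at least $\chi_p$. Similarly, let $\nu_\circ$ be the expected sum, with weight $k_*(a)$, over $a,x,y$ and over pairs of disjoint skeletons for $(0,x)$ and $(a,y)$. In this case $S=S_1\cup S_2$ is the union of both. By the Mecke formula for Poisson processes, each edge of a skeleton contributes a factor $I$. Moreover, given the skeleton, the other new edges and the old edges not touching $S$ keep their original independent laws.

The \textbf{tree measure} $\nu_p^*$ is obtained by replacing the distinct small clusters with independent ones, whose union is counted with multiplicity. We define $\nu_\circ^*$ in the same way, except that the small clusters of $0$ and $a$ keep their true joint law and remain distinct. Revealing the clusters one at a time shows that $\nu[f]\le\nu^*[f]$ for every $f\ge0$ that is increasing in the clusters being replaced.

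The tree measures have a simple description. Call an \textbf{arm} a sequence of $n\ge0$ links, each consisting of a new edge followed by a small cluster with a chosen exit point. A link has total weight $b$. After normalisation, $n$ is geometric and the clusters are independent and size-biased. Then:
\begin{itemize}
\item $\nu_1^*$ is one cluster with one arm, and has mass $\chi^*$;
\item $\nu_2^*$ is a central cluster with three arms, one of which ends at $0$, and has mass $\chi_2^*$;
\item $\nu_\circ^*$ is a central pair with one arm on each cluster, and has mass $\psi^*$.
\end{itemize}
In the same way $\nu_3^*$ has mass $\chi_3^*$. By regularity,
\begin{equation}\label{eq:S}
\nu_p^*[|S|^j]\preceq\chi_p\Bigl(\frac m\lambda\Bigr)^j\quad(p\le2,\ j\le3),\qquad
\nu_\circ^*[|S|^2]\preceq\psi^*\Bigl(\frac m\lambda\Bigr)^2\Bigl(1+\frac{N^-}{\lambda^2}\Bigr).
\end{equation}
Let $\Xi$ be the displacement along a normalised arm. It is symmetric, and since $\alpha<2$,
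\begin{equation}\label{eq:Xi}
\E|\Xi|^2\preceq\lambda(r^-)^2+\chi\sum_x|x|^2I(x)\preceq r^2 .
\end{equation}

\subsection{Blocking a connection}

Given a skeleton, let $\bar S$ be the union of the clusters at time $t$ that meet $S$, and let $h=I*\one_S$. The outer endpoints of the new edges leaving $S$ form a Poisson process $\cG$ of intensity $h$ on $S^c$. Thus $\bar S=S\cup X$, where $X$ is the union of the clusters of $\cG$ off $S$.

Let $L$ be the event that two points of $\cG$ coincide or are connected off $S$. Let $\cU$ be the event that $L$ fails and that no new edge outside the skeleton has both endpoints in $S$. On $\cU$ the skeleton is the only one for its points. Finally, let
\[
F(y)=\sum_zk(z)\,\E[|K_z|;y\in K_z],\qquad\text{so that}\qquad\|F\|_\infty\le\chi_2/|B| .
\]

\begin{lemma}\label{lem:branch}
Conditionally on the skeleton,
\begin{gather}
\E D_0(\bar S)\le\frac{\Psi(S)}{|B|}+\langle h,F\rangle,\qquad\E\Psi(\bar S)\le\Psi(S)+\|h\|_1\chi_2,\label{eq:up}\\
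\E[D_0(\bar S);\cU]\ge\P(\cU)\Bigl(\langle h,F\rangle-\|h\|_\infty\sum_zk(z)\bigl(\chi_2-\E|K_z^S|^2\bigr)-\|h\|_\infty^2\chi_3\Bigr).\label{eq:low}
\end{gather}
\end{lemma}

\begin{proof}
Fix $z$, let $Z=K_z^S$, and let $Y=\E|Z|-\E|K_z^{S'}|\big|_{S'=\bar S}$. Write $h(Z)=\sum_{y\in Z}h(y)$. Conditioning on $\cG$ and on the edges touching $X$ gives the identity
\[
\E Y=\E[|Z|;Z\cap\cG\ne\varnothing].
\]
The right side is at most $\E[|K_z|h(K_z)]$. Summing over $z$, with and without the weight $k$, proves \eqref{eq:up}.

The event $L$ is determined by the same conditioning, and is increasing in the edges given $\cG$. By Harris's inequality,
\[
\E[Y;L]=\P(L)\E|Z|-\E[|Z|;L,\,Z\cap\cG=\varnothing]\le\E[|Z|;L,\,Z\cap\cG\ne\varnothing].
\]
We subtract this from the identity and keep only the case that $Z$ contains exactly one point of $\cG$. Since deleting $Z$ makes $L$ less likely,
\[
\E[Y;L^c]\ge\P(L^c)\,\E\bigl[|Z|h(Z)e^{-h(Z)}\bigr].
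\]
As $Z\subseteq K_z$, we have
\[
|Z|h(Z)e^{-h(Z)}\ge|K_z|h(K_z)-\|h\|_\infty\bigl(|K_z|^2-|Z|^2\bigr)-\|h\|_\infty^2|K_z|^3 .
\]
The new edges inside $S$ are independent of $Y$ and $L$, so \eqref{eq:low} follows.
\end{proof}

We next show that the skeleton itself blocks few connections.

\begin{lemma}\label{lem:skel}
$\nu_1[\Psi(S)]\preceq\chi m^2/\lambda$ and $\nu_\circ[\Psi(S)]\preceq\psi^*m^2(1/\lambda+N^-/\lambda^2)$.
\end{lemma}

\begin{proof}
Fix a set $S$. If $z$ and $x$ are connected, but not off $S$, then any skeleton for $(z,x)$ has a node whose entry and exit points are not connected off $S$ at time $t^-$. Revealing that node first and summing over the arms on either side gives
\[
\Psi(S)\le(1-b)^{-2}\Psi^-(S).
\]
Next, let $C$ be the small cluster of a given vertex in the graph with a set $S'$ deleted. Lemma \ref{lem:cut} in that graph, summed over $z$, gives
\begin{equation}\label{eq:increment}
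\E\bigl[|C|\bigl(\Psi^-(S'\cup C)-\Psi^-(S')\bigr)\bigr]\le\chi_3^- .
\end{equation}
Now reveal the skeleton link by link, starting from the origin or from the central pair, and write $\Psi^-(S)$ as a sum of increments. In the term for a given link we use \eqref{eq:increment} for that link and bound the weight of every other link by $b$. Each link then contributes at most $\chi_3^-/\chi^-\preceq(m^-)^2$ relative to the tree measure, under which the mean number of links is $O(\lambda)$. Hence
\[
\nu_1[\Psi^-(S)]\preceq\chi^*\lambda(m^-)^2,\qquad\nu_\circ[\Psi^-(S)]\preceq\psi^*(N^-+\lambda)(m^-)^2 .
\]
The claim follows from Lemma \ref{lem:tree}.
\end{proof}

\begin{lemma}\label{lem:N}
$N\preceq1$ and $\psi^*\le(1+Cg\lambda)\psi$.
\end{lemma}

\begin{proof}
At time $t_*$ we have $\psi\ge\chi^2/2$. Two applications of \eqref{eq:increment}, and domination by independent clusters, show that $N(t_*)\preceq1$.

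At a later time, $\psi\,\E^\circ f(K_0\cup K_a,x,y)\le\nu_\circ[f(\bar S,x,y)]$ for every $f\ge0$. We bound the three terms of $N$ separately. For the first we use \eqref{eq:up}, Lemma \ref{lem:skel} and \eqref{eq:S}. For the second we use \eqref{eq:S} and the bound $\E|X|^2\le\|h\|_1^2\chi^2+\|h\|_1\chi_2$. For the third we use \eqref{eq:Xi} and $(r^-)^2\preceq r^2/\lambda$. Together these give
\[
N\le C_1(1+N^-/\lambda)\,\psi^*/\psi .
\]
Let $N_1$ be a constant larger than $4C_1(1+N(t_*))$, with $C_1\geq 1$, and suppose that $N\le N_1$ on $[t_*,t]$. Since $(\log(\psi/\chi^2))'\ge-CgN$, Lemma \ref{lem:tree} gives
\[
\psi^*/\psi\le1+CN_1g\lambda\le2
\]
when $g_*$ is small. Take $\lambda=g^{-1/7}\ge N_1$ if this is allowed, and $t^-=t_*$ otherwise. In both cases we obtain $N(t)<N_1$. By continuity, $N$ never reaches $N_1$.
\end{proof}

\subsection{The main terms}

From now on $t\ge t_1$ and $\lambda=g^{-1/7}$, so that $\lambda^{-1/6}=g^\kappa$. Let $\Xi_1,\Xi_2,\dots$ be independent copies of $\Xi$, and define
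\[
A=\hat g\,\P(\Xi_1+\Xi_2+\Xi_3\in B),\qquad Q=\hat g\,\P(\Xi_1+\dots+\Xi_4\in B).
\]
By \eqref{eq:Xi}, some set of diameter at most $r$ contains $\Xi_1+\Xi_2$ with probability bounded below. The variable $-\Xi_3-\Xi_4$ is an independent copy of $\Xi_1+\Xi_2$, so $Q\asymp g$.

\begin{lemma}\label{lem:terms}
Up to errors of order $g^{1+\kappa}$,
\[
\frac{\nu_1^*\langle h,F\rangle}{\chi^2}=A,\qquad
\frac{\nu_2^*\langle h,F\rangle}{\chi\chi_2}=A+2Q,\qquad
\frac{\nu_\circ^*\langle h,F(\cdot-x)\rangle}{\chi\psi^*}=A+Q,\qquad a_\times\le Q .
\]
\end{lemma}

\begin{proof}
Call a random vector $V$ \emph{short} if $\P(|V|>Cr\lambda^{-2/(3\alpha)})\preceq\lambda^{-1/6}$. Since $r^-\asymp r\lambda^{-1/\alpha}$ and $\alpha<2$, the following are short:
\begin{itemize}
\item a sample from $I/\|I\|_1$, by direct computation;
\item a sample from $\tau^-/\chi^-$, by \eqref{eq:reg};
\item the vector $x-y$ under $\E^\circ$ at time $t^-$, by Lemma \ref{lem:N};
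\item a sample from $\E^-[|K|;\,\cdot\in K]/\chi_2^-$, because $\E^-[|K||K\cap H|]^2\le\chi_3^-\,\E^-|K\cap H|$ for every set $H$.
\end{itemize}
Below, $V$ denotes a sum of boundedly many such vectors, independent of the $\Xi_i$.

Each new edge of an arm is uniform on a ball whose radius is determined by its arrival time. With probability $1-O(\lambda^{-1/3})$ the arm contains an edge arriving after time $t-\frac13\log\lambda$, and the radius for such an edge is at least $cr\lambda^{-1/(3\alpha)}$. Translating a uniform point of a ball of radius $\varrho$ by $w$ changes its law by $O(|w|/\varrho)$ in total variation. Consequently, for $j\geq1$,
\begin{equation}\label{eq:smooth}
\P(\Xi_1+\dots+\Xi_j+V\in B)=\P(\Xi_1+\dots+\Xi_j\in B)+O(\lambda^{-1/6}).
\end{equation}

The three-point function is bounded pointwise by its tree version, and the total difference is $\chi_2^*-\chi_2$. By Lemma \ref{lem:tree}, uniformly in $y$,
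\begin{equation}\label{eq:F}
F(y)=\frac{\chi m}{|B|}\Bigl(\P(y+\Xi_1+\Xi_2+V\in B)+O(g\lambda)\Bigr).
\end{equation}
The expected contribution of one normalised arm to $h$ has total mass
\[
\|I\|_1m^-\frac b{1-b}=b^2u^-\chi^*=\bigl(1+O(1/\lambda)\bigr)\frac m\chi .
\]
By the memoryless property of the geometric law, this mass is distributed as $\Xi+V$ when seen from either end of the arm. Seen from the tip of a different arm, it is distributed as the sum of two independent copies of $\Xi$ and a short vector. By \eqref{eq:smooth} and \eqref{eq:F}, the arm ending at the centre of $F$ therefore contributes $A+O(g^{1+\kappa})$ to the mean of $\langle h,F\rangle/\chi$, and every other arm contributes $Q+O(g^{1+\kappa})$. Clusters not belonging to an arm contribute $O(g/\lambda)$. This proves the first three claims.

For the last claim, condition on a skeleton under $\nu_\circ$. If $0\nlr a$, every point of $K_0\setminus S_1$ is joined off $S$ to a new edge leaving $S_1$. The same holds for $K_a$ and $S_2$, and the two connections are disjoint. By the BK inequality,
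\[
\chi\psi\,a_\times\le\nu_\circ^*\langle f_1,k*f_2\rangle,\qquad\text{where }f_i=\one_{S_i}+\tau*I*\one_{S_i}.
\]
By \eqref{eq:S}, Lemma \ref{lem:N} and Cauchy--Schwarz, the terms involving a summand $\one_{S_i}$ or a central cluster contribute $O(\psi^*m^2/(\lambda|B|))$. In the remaining term, $\tau$ is at most $\chi^*$ times the law of $\Xi+V$. Each arm thus supplies mass $(1+O(1/\lambda))m$, displaced from its attachment point by two copies of $\Xi$ and a short vector. The arms are independent, so \eqref{eq:smooth} gives $a_\times\le Q+O(g^{1+\kappa})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
The bounds on $N$ and $a_\times$ have been proved. Counting each connection once for each of its skeletons gives
\[
\chi^2a_1\le\nu_1[D_0(\bar S)]\qquad\text{and}\qquad\chi\psi\,a_\circ\le\nu_\circ[D_x(\bar S)].
\]
The upper bounds on $a_1$ and $a_\circ$ now follow from \eqref{eq:up} and Lemmas \ref{lem:skel}--\ref{lem:terms}.

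For the lower bounds, let $p\in\{1,2\}$. The skeleton is unique on $\cU$, so
\[
\chi\chi_pa_p\ge\nu_p[D_0(\bar S);\cU].
\]
We apply \eqref{eq:low}, using $\|h\|_\infty\le\|I\|_\infty|S|$ and $\|h\|_1=\|I\|_1|S|$. The result falls short of $\nu_p^*\langle h,F\rangle$ by at most four error terms, which we estimate with \eqref{eq:I} and \eqref{eq:S}.

First, a union bound gives $1-\P(\cU)\le\|I\|_\infty|S|^2+\|h\|_\infty\|h\|_1\chi$. Hence
\[
\nu_p\bigl[(1-\P(\cU))\langle h,F\rangle\bigr]\preceq\lambda^3g^2\chi\chi_p .
\]
Second, uniqueness on $\cU$, the inclusion $S\subseteq K$ and Lemma \ref{lem:cut} give
\[
\nu_p\Bigl[\P(\cU)\|h\|_\infty\sum_zk(z)\bigl(\chi_2-\E|K_z^S|^2\bigr)\Bigr]\le\|I\|_\infty\frac{\chi_{p+4}}{|B|}\preceq\lambda^4g^2\chi\chi_p .
\]
Third, $\nu_p[\|h\|_\infty^2]\,\chi_3\preceq\lambda^6g^2\chi\chi_p$.

Fourth, we must replace $\nu_p$ by $\nu_p^*$. A skeleton with an extra marked point in $S$ is a term of $\nu_{p+1}$. Every term of $\nu_{p+1}$ is at most the corresponding term of $\nu_{p+1}^*$, and the differences sum to at most $\chi_{p+1}^*-\chi_{p+1}$. By Lemma \ref{lem:tree},
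\[
\nu_p^*\langle h,F\rangle-\nu_p\langle h,F\rangle\le\|I\|_1\|F\|_\infty\bigl(\chi_{p+1}^*-\chi_{p+1}\bigr)\preceq\lambda^2g^2\chi\chi_p .
\]
Since $\lambda^6g^2=g^{8/7}$, Lemma \ref{lem:terms} completes the proof.
\end{proof}

\section{The susceptibility and the infinite cluster density}

\subsection{Leaving the critical window}

We first give a criterion for percolation, by a renormalisation argument in the spirit of Newman and Schulman \cite{NS}.

\begin{lemma}\label{lem:perc}
There is a constant $C_0$ with the following property. Partition $\Z^d$ into cubes of side $\ell\ge r$, with a uniformly random offset. Let $s\ge1$, and let $f$ be the probability that the cut-off cluster $K$ has at least $s$ vertices in the cube containing the origin. If $fs\ge C_0\ell^\alpha$ and $f\ell^d\ge C_0s$, then $\P_\beta(|K|=\infty)\ge f/2$.
\end{lemma}

\begin{proof}
Extend the partition to a stationary nested sequence of partitions into \emph{$n$-cubes} of side $\ell_n=2^n\ell$. The edges absent from the cut-off model have intensity $\beta(\|x-y\|\vee r)^{-d-\alpha}$. They therefore contain independent families, indexed by $n\ge1$, such that the $n$th family has intensity $c\ell_n^{-d-\alpha}$ between any two points of the same $n$-cube.

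Let $s_n=2^{2dn/3}s$. A \emph{$0$-piece} is the intersection of a cut-off cluster with a $0$-cube, provided it has at least $s$ vertices. The \emph{$n$-pieces} are formed by merging $(n-1)$-pieces along edges of the $n$th family and keeping the unions that have at least $s_n$ vertices. Let $f_n$ be the probability that the origin lies in an $n$-piece.

Put $R_n=c_1f2^{-dn/6}\ell_n^d$, where $c_1\sum_{n\ge1}2^{-dn/6}=1/4$. The $n$-cubes whose $(n-1)$-pieces have total size less than $R_n$ account for at most $R_n/\ell_n^d$ of $f_{n-1}$. In any other $n$-cube, consider a piece $P$ with $|P|<s_n$, and note that $s_n\le R_n/2$ when $C_0$ is large. The other pieces can be divided into at least $R_n/(6s_{n-1})$ disjoint sets, each of size at least $s_{n-1}$ and each contained in one piece. These sets are joined to $P$ independently, and the expected number joined is at least
\[
c\min\bigl\{\ell_n^{-d-\alpha}s_{n-1}R_n,\;R_n/s_{n-1}\bigr\}\succeq C_02^{dn/10},
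\]
where we used $\alpha\le2d/5$. By Chebyshev's inequality, at least $2^d$ of them are joined to $P$ except with probability $e_n\preceq2^{-dn/10}/C_0$. In that case $P$ lies in an $n$-piece. Thus
\[
f_n\ge(1-e_n)f_{n-1}-c_1f2^{-dn/6}.
\]
For large $C_0$ this gives $f_n\ge f/2$ for every $n$, and the claim follows since $s_n\to\infty$.
\end{proof}

\begin{lemma}\label{lem:exit}
Suppose that $T<\infty$.
\begin{enumerate}
\item If $\phi(T)=0.99$, then $\E_\beta|K|\asymp\chi(T)$ and $\E_\beta|K|^2\asymp\chi_2(T)$.
\item If $\phi(T)=1.01$, then $\P_\beta(|K|=\infty)\succeq\chi(T)/m(T)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case, $(1/\chi)'\ge-W$ gives $\chi\le100\chi(T)$ at all later times. Hence $\int_T^\infty\phi\,dt\preceq1$, and the claim follows from \eqref{eq:flows}.

In the second case, let $H$ be a large constant. While $1.01\le\phi\le H$ and $a_1\le1/400$, we have $\phi'\ge1/200$. If $g_*$ is small in terms of $H$, then \eqref{eq:flows} and Lemma \ref{lem:regular} show that $\phi$ reaches $H$ within time $200H$. During this time the model stays regular, and $g$, $\chi$ and $m$ change by factors bounded in terms of $H$.

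We apply Lemma \ref{lem:perc} at the time when $\phi=H$, with $s=m/4$ and $\ell=\lceil C_2r\sqrt H\rceil$. Here $s\geq1$ because $m\ge\chi=H/W$. By \eqref{eq:reg}, the expected number of points of $K$ outside the cube of the origin is at most
\[
C\sum_x|x|\tau(x)/\ell\preceq\chi/C_2 .
\]
For a large $C_2$ independent of $H$, Markov's inequality and \eqref{eq:reg} give $f\succeq\chi/m$. Therefore
\[
fs\,\ell^{-\alpha}\succeq H^{1-\alpha/2}\qquad\text{and}\qquad f\ell^d/s\succeq1/\hat g,
\]
with constants independent of $H$. Both exceed $C_0$ if we choose $H$ large and then $g_*$ small.
\end{proof}

\subsection{Proofs of the main theorems}\label{sec:final}

Implicit constants may now depend also on $\alpha$ and $t_*$, but are uniform in $\beta$ for $(\alpha,\beta)\in U$. Constants $C$ appearing in exponents still depend only on $d$ and the norm.

\begin{proof}[Proof of Theorems \ref{thm:log} and \ref{thm:eps}]
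\emph{The vertex factors.} Let $t\le T$ be large. Integrating the inequality for $g$ in Theorem \ref{thm:main} shows that $g\asymp1/t$ if $\eps=0$, and that $c\eps\le g\le C\eps$ after a bounded time if $\eps>0$. Hence
\begin{equation}\label{eq:u}
u\asymp t^{-1/2},\quad\rho\succeq1\quad(\eps=0);\qquad\qquad
u\asymp e^{-\eps t/2},\quad\rho\succeq e^{-C\eps^{1+\kappa}t}\quad(\eps>0).
\end{equation}
Once $r\ge2r(t_*)$, Russo's formula gives $\partial_\beta\chi\succeq\psi=\chi^2\sqrt{\rho u}$.

For the reverse bound we recall the fluctuation argument of \cite{AKN,Newman}. Let $Y$ be the number of edges of $K$, ignoring loops, minus the total intensity of the pairs touching $K$. Differentiating the probability of each finite cluster gives $\beta\,\partial_\beta\chi=\E[|K|Y]$. Exploring $K$ one pair at a time exhibits $Y$ as the final value of a martingale, with $\E Y^2\preceq\chi$. So $\partial_\beta\chi\preceq\sqrt{\chi\chi_2}=\chi^2\sqrt u$. Since $-\partial_\beta(1/\phi)=\partial_\beta\chi/(W\chi^2)+1/(\beta\phi)$, we conclude that
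\begin{equation}\label{eq:trans}
e^t\sqrt{\rho u}\preceq-\partial_\beta(1/\phi)\preceq e^t\sqrt u .
\end{equation}
The left side tends to infinity with $t$ when $\eps$ is small.

\emph{Locating the critical point.} By \eqref{eq:flows}, $\phi$ crosses $0.99$ or $1.01$ with non-zero speed at time $T$. Each type of exit is therefore an open condition on $(\alpha,\beta)$. By Lemma \ref{lem:exit}, exit at $0.99$ implies $\beta<\beta_c$, and exit at $1.01$ implies $\beta>\beta_c$, for $|\beta-\beta_0|<\eta$.

Suppose that $|\beta_c(\alpha)-\beta_0|<\eta$, as is the case when $\eps=0$. Then $T(\beta_c)=\infty$. Moreover
\begin{equation}\label{eq:crit}
1\le\phi\le1+Cg_*\qquad\text{for $\beta=\beta_c$ and all $t\ge t_*$},
\end{equation}
since otherwise \eqref{eq:flows} would drive $\phi$ to an exit. As $\phi$ is increasing in $\beta$, we have $T(\beta')\ge T(\beta)$ for $\beta'$ between $\beta$ and $\beta_c$. We may therefore integrate \eqref{eq:trans} from $\beta$ to $\beta_c$ at any large time $t\le T(\beta)$. The integral is bounded, so $T(\beta)<\infty$ whenever $\beta\ne\beta_c$.

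In particular, when $\eps=0$ the parameters $\beta_0\pm\eta/2$ exit on opposite sides. By openness they also do so for all small $\eps>0$. Hence $|\beta_c(\alpha)-\beta_0|<\eta$ for all $0\le\eps<\eps_0$, and the previous paragraph applies.

\emph{The width of the window.} Let $h=|\beta-\beta_c|$ and $T=T(\beta)$, so that $T\to\infty$ as $h\downarrow0$. By \eqref{eq:crit}, the integral of \eqref{eq:trans} at time $T$ is of order one. With \eqref{eq:u} this yields
\begin{equation}\label{eq:window}
h\asymp e^{-T}T^{1/4}\quad(\eps=0),\qquad\qquad
e^{-(1-\eps/4)T}\preceq h\preceq e^{-(1-\eps/4-C\eps^{1+\kappa})T}\quad(\eps>0).
\end{equation}
Lemma \ref{lem:exit} gives
\[
\E_{\beta_c-h}|K|\asymp e^T,\qquad\frac{\E_{\beta_c-h}|K|^2}{\E_{\beta_c-h}|K|}\asymp u(T)e^{2T},\qquad
\P_{\beta_c+h}(|K|=\infty)\succeq\frac{e^{-T}}{u(T)} .
\]
Note that $\gamma_0=1/(1-\eps/4)$ and $b_0=(1-\eps/2)/(1-\eps/4)$. Substituting \eqref{eq:u} and \eqref{eq:window} proves all the subcritical estimates in both theorems, as well as the lower bounds on the density.

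\emph{The critical volume tail.} Let $\beta=\beta_c$, and let $\mathcal M_t(z)=\E[1-e^{-z|K|}]$ be the magnetisation at time $t\le\infty$. This is the probability that $K$ meets an independent Poisson set of intensity $z$. Condition on the cut-off cluster $K$ and on the final configuration off $K$. The probability that no later edge joins $K$ to a vertex connected off $K$ to the Poisson set is $e^{-\Lambda}$, where $\E[\Lambda\mid K]\le|K|W\mathcal M_\infty(z)$. By Jensen's inequality,
\[
\mathcal M_\infty(z)\le\mathcal M_t\bigl(z+W\mathcal M_\infty(z)\bigr).
\]
Take $z=1/(M_3m)$. The bound $1-e^{-x}\le x-x^2/2+x^3/6$ and concavity show that
\[
\mathcal M_t(z')\le\Bigl(1-\frac1{3M_3}\Bigr)\chi z'\qquad\text{for all }z'\ge z .
\]
Combining the last two displays with \eqref{eq:crit} gives $\mathcal M_\infty(z)\preceq\chi/m$. Together with \eqref{eq:reg}, this shows that
\[
\P_{\beta_c}(|K|\ge m/2)\asymp\chi/m .
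\]
When $\eps>0$ we have $m\asymp e^{(2-\eps/2)t}$ and $\chi/m\asymp e^{-(1-\eps/2)t}$. Since $m$ is continuous in $t$ and $(2-\eps)/(4-\eps)=(d-\alpha)/(d+\alpha)$, the volume tail in Theorem \ref{thm:eps} follows.

\emph{Upper bounds on the density.} We apply \eqref{eq:DM} with $\beta_2=\beta_c+h$. When $\eps=0$, take $\beta_1=\beta_c-h$ and let $n\to\infty$, to obtain
\[
\P_{\beta_c+h}(|K|=\infty)\preceq h^2\,\E_{\beta_c-h}|K|\asymp h\Bigl(\log\frac1h\Bigr)^{1/4}.
\]
When $\eps>0$, take $\beta_1=\beta_c$ and $n=\lceil h^{-2}\rceil$. The volume tail then gives $\P_{\beta_c+h}(|K|=\infty)\preceq h^{b_0}$.
\end{proof}

\end{document}
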